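\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[english]{babel}

\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prob}{Problem}
\newtheorem{rema}{Remark}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\cP{{\mathcal P}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cT{{\mathcal T}}
\def\Ga{\Gamma}

\title[A classification of $\RR$-covered Anosov flows]{\bf $\RR$-covered Anosov flows on hyperbolic $3$-manifolds: a classification by surgeries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the $\RR$-covered (equivalently, contact) Anosov flows with orientable foliations on closed oriented hyperbolic $3$-manifolds. They are in one-to-one correspondence with the following data:
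\begin{itemize}
\item a pseudo-Anosov homeomorphism of a possibly disconnected surface, which reverses an orientation of its invariant foliations;
\item Fried surgeries of the same sign on its suspension, involving all the singular orbits, such that the meridian of each new orbit with $p$ prongs crosses the fiber $p-2>0$ times.
\end{itemize}
In particular, we determine which hyperbolic manifolds carry such a flow.

As a consequence, all but finitely many $1/b$-surgeries on any hyperbolic fibered knot in $S^3$ carry an Anosov flow. Also, every closed oriented $3$-manifold is one Dehn surgery away from a hyperbolic manifold with the same homology carrying an Anosov flow.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{General setting}
Which closed $3$-manifolds carry Anosov flows, and how can these flows be listed? The answer is known for solvable manifolds \cite{Pl} and for circle bundles \cite{Gh}, where all the flows are algebraic up to orbit equivalence. Hyperbolic manifolds have no algebraic model. The first examples on them were built by Goodman \cite{Go}, by surgery along periodic orbits.

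Fried \cite{Fr} proved that every transitive Anosov flow comes by surgery from the suspension of a pseudo-Anosov map. However, each flow has infinitely many such presentations, and none of them is preferred. Recent work has settled uniqueness and finiteness on hyperbolic manifolds: a flow is determined by the free homotopy classes of its periodic orbits \cite{BFM}, and each manifold carries finitely many flows \cite{BoCo,GaLi}. These results do not say which flows exist.

\subsection{$\RR$-covered flows and their regulating flows}
An Anosov flow is \emph{$\RR$-covered} when the lift of its weak stable foliation to the universal cover has leaf space $\RR$. Apart from suspensions, these are exactly the flows which are orbit equivalent to contact Anosov flows \cite{Ba2,Ma}. We consider the following case of the classification problem.

\begin{prob}\label{problem}
Determine the closed hyperbolic $3$-manifolds which carry an $\RR$-covered Anosov flow, and list these flows without repetition.
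\end{prob}

We solve it for flows whose weak foliations are transversely orientable. Every Anosov flow on an oriented manifold has this property on a cover of degree at most two. We make no claim about non-$\RR$-covered flows.

Throughout, $M$ is closed, connected and oriented. Two flows on $M$ are \emph{equivalent} if a homeomorphism isotopic to the identity maps the orbits of one onto the orbits of the other. It may reverse the direction of time.

Thurston, Calegari and Fenley \cite{Th,Ca,Fe2} attached to each $\RR$-covered flow as above a pseudo-Anosov flow, its \emph{regulating flow}, transverse to the weak stable foliation. We show that regulating flows have a very special form, and that every flow of this form gives back an Anosov flow.

\subsection{Statement of the main results}
Let $\psi$ be a pseudo-Anosov flow on $M$ whose set of singular orbits $\Ga=\gamma_1\cup\dots\cup\gamma_k$ is not empty. Let $p_i\geq3$ be the number of stable prongs of $\gamma_i$. Let $m_i$ be its meridian, oriented by the direction of $\gamma_i$ and the orientation of $M$. A class $c\in H^1(M\setminus\Ga;\ZZ)$ is a \emph{Birkhoff class} if it is dual to a possibly disconnected Birkhoff section with boundary on $\Ga$ (see Section~\ref{ss.blowup}).

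\begin{defi}\label{d.balanced}
The pair $(\psi,c)$ is \emph{balanced} if $c$ is a Birkhoff class and
\begin{enumerate}
\item there is $\varepsilon\in\{+1,-1\}$ such that $c(m_i)=\varepsilon(p_i-2)$ for every $i$;
\item for every loop $\alpha$ in $M\setminus\Ga$, the integer $c(\alpha)$ is odd if and only if $\alpha$ reverses the transverse orientation of the stable foliation.
\end{enumerate}
\end{defi}

We consider balanced pairs up to isotopy and reparametrization, and we identify $(\psi,c)$ with the time-reversed pair $(-\psi,-c)$.

\begin{theo}\label{t.main}
A manifold carrying a balanced pair is hyperbolic. For every closed oriented hyperbolic $3$-manifold $M$, there is a natural bijection between the balanced pairs on $M$ and the equivalence classes of $\RR$-covered Anosov flows on $M$ with transversely orientable foliations.
\end{theo}

Balanced pairs can be written down from surface homeomorphisms. Take:
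\begin{itemize}
\item a closed translation surface $S$, possibly disconnected;
\item an affine homeomorphism $f$ of $S$, transitive on the components, with derivative $\mathrm{diag}(-\lambda^{-1},-\lambda)$ for some $\lambda>1$;
\item a non-empty finite $f$-invariant set $\Sigma$ containing the cone points.
\end{itemize}
Perform a Fried surgery on each orbit of the suspension of $f$ through $\Sigma$. Call these surgeries \emph{balanced} if the new orbits have $p_i\geq3$ prongs and their oriented meridians have algebraic intersection $\varepsilon(p_i-2)$ with $S$, for a common sign $\varepsilon$. Once $\varepsilon$ is chosen, this is one linear equation and one inequality for each new meridian. In these terms, Theorem~\ref{t.main} reads as follows.

\begin{theo}\label{t.list}
A closed oriented $3$-manifold is hyperbolic and carries an $\RR$-covered Anosov flow with transversely orientable foliations if and only if it is obtained by balanced surgeries from some $(S,f,\Sigma)$. Up to orbit equivalence, each such flow comes from exactly one choice of $(S,f,\Sigma)$ and of surgery slopes, up to topological conjugacy and replacing $f$ by $f^{-1}$.
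\end{theo}

The Anosov flow in this statement is not the flow produced by the surgeries, which is singular. It is another flow on the same manifold.

\subsection{Anosov flows on surgeries along fibered knots}
Theorem~\ref{t.main} gives Anosov flows with no assumption on the singularities of the monodromy or on the orientability of its foliations.

\begin{theo}\label{t.knots}
Let $K$ be a fibered knot of genus $g$ with pseudo-Anosov monodromy in a closed oriented $3$-manifold $Y$. Assume that the plane field tangent to the fibers is trivial on the exterior of $K$. This always holds when $Y$ is an integer homology sphere.

Then there is $\delta>0$ such that $Y_{a/b}(K)$ is hyperbolic and carries an $\RR$-covered Anosov flow whenever
$$b>0,\qquad 0<|a/b|<\delta,\qquad (2g-1)b\equiv1 \pmod a.$$
In particular, this is true for all but finitely many slopes $\pm1/b$.
\end{theo}

\begin{coro}\label{c.homology}
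Every closed oriented $3$-manifold $Y$ contains a knot on which infinitely many Dehn surgeries yield hyperbolic manifolds that have the integral homology of $Y$ and carry $\RR$-covered Anosov flows.
\end{coro}

For the figure-eight knot, we obtain all slopes $a/b$ with $b\geq2$ and $b\equiv1\pmod a$. This contradicts the assertion in \cite{Yu} that non-integral surgeries on this knot carry no Anosov flow. We have not located the source of the disagreement in \cite{Yu}. For that reason, Section~\ref{ss.check} gives a second proof for the slopes $\pm(b-1)/b$, which uses only Goodman's surgery.

\subsection{The method and earlier work}
Our starting point is the method of Bonatti and Iakovoglou \cite{BI}. When two flows differ by surgeries, their punctured orbit spaces have a common universal cover. Rectangles which avoid the punctures pass from one plane to the other, and the effect of the surgeries is read in the holonomy around the punctures. In \cite{BI} this serves to decide whether a surgered Anosov flow is $\RR$-covered. We apply it to singular flows, and we follow the holonomy of the \emph{directions} of the leaves.

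This computation describes the lifts to $\RR$ of the action of $\pi_1(M)$ on the circle at infinity of $\psi$. Such lifts have been used to construct left orders, and the obstruction to their existence is a known Euler class; see \cite{CaDu,BGH}. The congruence in Theorem~\ref{t.knots} is of the kind found by Hu \cite{Hu} for the vanishing of Euler classes after Dehn filling. What we add is that a lift given by a Birkhoff class acts properly on a space of triples of real numbers. Passing from such an action to a flow is Thurston's construction of \emph{extended convergence groups} \cite{Th}.

Other surgery constructions of Anosov flows appear in \cite{FH,BBMY,BST}. From these we borrow only the idea, used in \cite{BBMY}, of reading a surgery on an orbit contained in a fiber as a Dehn twist. It is needed only in Section~\ref{ss.check}.

\subsection{Structure of the paper}
Section~\ref{s.prelim} states the known results that we use. Section~\ref{s.cover} introduces the common cover and describes the lifts of the circle action. In Section~\ref{s.existence} we build an Anosov flow from a balanced pair. In Section~\ref{s.converse} we show that this construction is bijective, which proves Theorems~\ref{t.main} and~\ref{t.list}. Section~\ref{s.knots} treats fibered knots, and Section~\ref{s.explicit} gives examples.

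\section{Pseudo-Anosov flows and $\RR$-covered Anosov flows}\label{s.prelim}

A general reference for this section is \cite{BaMa}. We write $G=\pi_1(M)$.

\subsection{Orbit spaces, blow-ups and surgeries}\label{ss.blowup}
Our pseudo-Anosov flows are topological. We will use the following facts.
\begin{itemize}
\item A nonsingular expansive flow on a closed $3$-manifold is pseudo-Anosov \cite{IM,Pa}.
\item A pseudo-Anosov flow on an atoroidal manifold is transitive \cite{Mo}.
\item A transitive pseudo-Anosov flow is equivalent to a smooth one, which is an Anosov flow if there is no singular orbit \cite{Sh,AT}.
\end{itemize}

The orbit space of the lift of $\psi$ to $\tilde M\simeq\RR^3$ is an oriented plane $\cP$ with two singular foliations $F^s$ and $F^u$. The group $G$ is torsion free and preserves this structure. The singular points form a closed discrete set, each leaf contains at most one of them, and a stable leaf meets an unstable leaf at most once.

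Let $V=M\setminus\Ga$. A \emph{blow-up} of $\psi$ is a compactification $\overline V$ of $V$ by boundary tori, as in \cite{Fr}. The flow extends to $\overline V$ after reparametrization. The inclusion of $V$ extends to a continuous map $\overline V\to M$, which sends the tori onto the orbits $\gamma_i$. The stable and unstable half-leaves of $\gamma_i$ end on disjoint closed orbits of the corresponding torus. Smooth pseudo-Anosov flows have blow-ups.

A \emph{Fried surgery} collapses a boundary torus along another slope. If this slope meets the stable half-leaves $p\geq2$ times, one gets a pseudo-Anosov flow with the same blow-up, and the new orbit has $p$ prongs.

A class $c\in H^1(V;\ZZ)$ is a \emph{Birkhoff class} if, for some blow-up, it is represented by a fibration $\overline V\to\RR/\ZZ$ which increases strictly along the orbits. A fiber $\overline S$ is then a Birkhoff section, and $c$ determines it up to isotopy along the flow. Collapsing each boundary circle of $\overline S$ gives a closed surface $S$ with a finite subset $\Sigma$. The first return map induces a pseudo-Anosov homeomorphism $f$ of $S$, whose singularities lie in $\Sigma$ \cite{Fr}.

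\subsection{The circle at infinity}
Let $Q=[0,1]^2\setminus\{(0,0)\}$. A map from $Q$ or $[0,1]^2$ to $\cP$ is \emph{foliated} if it sends horizontal segments into stable leaves and vertical segments into unstable leaves. The flow \emph{has no perfect fits} if there is no proper foliated embedding of $Q$ in $\cP$. A \emph{ray} is a properly embedded half-line in a leaf.

\begin{theo}[Fenley \cite{Fe3}; see also \cite{BFM,BaMa}]\label{t.circle}
Let $\psi$ be a pseudo-Anosov flow with a singular orbit and without perfect fits. Then $G$ is Gromov hyperbolic, so $M$ is hyperbolic by geometrization. The action of $G$ extends to a closed disc $\cD=\cP\cup\partial\cP$, and the following hold.
\begin{enumerate}
\item Every ray converges to a point of $\partial\cP$. Two rays with the same endpoint eventually coincide.
\item For each of the two foliations, the endpoints of its rays are dense in $\partial\cP$.
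\item If $y_n$ and $z_n$ lie on a common leaf of $F^s$ and converge to $y,z\in\cP$, then $y$ and $z$ lie on a common leaf of $F^s$. The same holds for $F^u$.
\item Let $g\neq1$. If $g$ fixes $x\in\cP$, then the fixed points in $\partial\cP$ of some power of $g$ are the endpoints of $F^s(x)$ and $F^u(x)$. Those of one leaf are attracting and those of the other are repelling. If $g$ fixes no point of $\cP$, then each nontrivial power of $g$ has at most two fixed points in $\partial\cP$.
\end{enumerate}
\end{theo}

\begin{theo}[Barthelm\'e--Frankel--Mann \cite{BFM}]\label{t.BFM}
Two pseudo-Anosov flows on a closed hyperbolic $3$-manifold are equivalent if the same elements of $G$ have fixed points in their orbit spaces.
\end{theo}

We write $T(y)=y+1$. Given an orientation-preserving action of $G$ on $\RR/\ZZ$, a \emph{lift} is an action on $\RR$ which commutes with $T$ and projects to it.

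\subsection{$\RR$-covered flows}
Let $X$ be an $\RR$-covered Anosov flow with transversely orientable foliations on a hyperbolic manifold $M$. It is not a suspension, so its orbit space is described by the next result.

\begin{theo}[Barbot \cite{Ba1}, Fenley \cite{Fe1}]\label{t.skew}
The orbit space of $X$ can be identified with the strip $\{(x,z)\in\RR^2: x<z<x+1\}$. The stable and unstable leaves are the level sets of $z$ and of $x$. The group $G$ acts on both coordinates by one action $\rho_X$ on $\RR$, which commutes with $T$. The action $\rho_X$ determines $X$ up to equivalence.
\end{theo}

Let $\ell\colon\tilde M\to\RR$ send each point to the coordinate $z$ of its weak stable leaf. This map is equivariant for $\rho_X$.

\begin{theo}[Thurston, Calegari, Fenley]\label{t.regulating}
There is a pseudo-Anosov flow $\psi$ on $M$ such that:
\begin{enumerate}
\item $\ell$ maps each lifted orbit of $\psi$ homeomorphically onto $\RR$;
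\item $\psi$ has a singular orbit and no perfect fits;
\item the action of $G$ on the circle at infinity of $\psi$ is conjugate to the action induced by $\rho_X$ on $\RR/\ZZ$.
\end{enumerate}
\end{theo}

The flow is constructed in \cite{Th,Ca,Fe2} from two laminations of the universal circle of the weak stable foliation. For the absence of perfect fits, and for the identification of $\partial\cP$ with this universal circle, see \cite{Fe3,Fe4}. For the identification of the universal circle with $\RR/\ZZ$, see \cite{Th,BaFe}.

\section{The surgeries and the circle at infinity}\label{s.cover}

\subsection{The common cover}
Let $\cP^\circ$ be the complement of the singular points in $\cP$, and let $\hat\cP$ be its universal cover. This is the orbit space of the lift of $\psi$ to the universal cover of $V$. It is therefore unchanged by surgeries along $\Ga$; this is the common cover of \cite{BI}. The group $\pi=\pi_1(V)$ acts on $\hat\cP$. The deck group of $\hat\cP\to\cP^\circ$ is the kernel of $\pi\to G$, which is normally generated by the meridians $m_i$.

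Suppose that $c$ is a Birkhoff class. Then $\hat\cP$ is also the interior of the universal cover $\overline\cP$ of a component of $\overline S$. The universal cover of $\overline V$ is $\overline\cP\times\RR$, with deck transformations
\begin{equation}\label{e.deck}
h(\hat x,t)=(h\hat x,\,t+c(h)),\qquad h\in\pi.
\end{equation}
The flat structure of $f$ gives a developing map $\mathrm{dev}\colon\hat\cP\to\RR^2$. It sends stable leaves into horizontal lines and unstable leaves into vertical lines.

\begin{defi}
A \emph{tile} is the image $B$ of a foliated embedding of $[0,1]^2$ in $\cP$ which contains no singular point, except possibly one corner. A \emph{lifted tile} is a lift to $\hat\cP$ of the simply connected set $B^\circ=B\cap\cP^\circ$.
\end{defi}

Every point of $\cP$ has a neighbourhood which is a finite union of tiles. The next lemma is the form in which we use the transfer of rectangles of \cite{BI}.

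\begin{lemm}\label{l.rectangle}
Assume that $\psi$ has a Birkhoff class. Then every lifted tile is relatively compact in $\overline\cP$, and $\psi$ has no perfect fits.
\end{lemm}
\begin{proof}
Let $j\colon Q\to\cP^\circ$ be a foliated embedding, and let $\hat\jmath$ be a lift to $\hat\cP$. Each horizontal or vertical segment of the square meets $Q$ in an interval. Hence
$$\mathrm{dev}\circ\hat\jmath\,(r,s)=(x(r),y(s))$$
for two functions $x,y\colon[0,1]\to\RR$. They are continuous and strictly monotone, as one sees on the two compact sides $s=1$ and $r=1$.

Thus $\hat\jmath(Q)$ is a Euclidean rectangle of finite size with one corner removed. Since $S$ is complete, the projection of this rectangle to $S$ extends to the missing corner. Near that corner, the rectangle is a sector of angle $\pi/2$, either at a regular point or between two consecutive prongs at a point of $\Sigma$. In both cases $\hat\jmath(Q)$ is relatively compact in $\overline\cP$. This proves the first assertion, since tiles without a singular corner have compact lifts.

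Suppose now that $j\colon Q\to\cP$ is a proper foliated embedding. Its image contains finitely many singular points, all on its sides. After restricting to a smaller square at the missing corner, we may assume that it contains none. The map $\overline S\to M$ lifts to a continuous map $\overline\cP\to\tilde M$, so the projection $\hat\cP\to\cP$ extends continuously to $\overline\cP$. Therefore $j(Q)$ is relatively compact in $\cP$, which contradicts properness.
\end{proof}

By Theorem~\ref{t.circle}, a manifold carrying a balanced pair is therefore hyperbolic.

\subsection{The holonomy of the stable directions}
In the rest of this section, $\psi$ has a singular orbit and no perfect fits. We do not assume that it has a Birkhoff class. We identify $\cD$ with the closed unit disc, preserving orientations, and $\partial\cP$ with $\RR/\ZZ$.

Let $C=\{(x,y)\in\cP\times\cD: x\neq y\}$. The map $(x,y)\mapsto\arg(y-x)$ is a homotopy equivalence from $C$ to a circle. A point of the universal cover $\tilde C$ is thus a pair $(x,y)$ with a real value of this argument. The part of $\tilde C$ over $\cP\times\partial\cP$ is $\cP\times\RR$, and the deck transformation which adds a full turn acts there as $T$. We also call this deck transformation $T$. For $g\in G$, each lift $\tilde g$ of $g|_{\partial\cP}$ to $\RR$ determines a lift of $g\times g$ to $\tilde C$.

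A \emph{stable direction} at $x\in\cP^\circ$ is one of the two components of $F^s(x)\setminus\{x\}$. A \emph{lifted direction} is a stable direction together with a continuous real determination of $y\mapsto\arg(y-x)$ on it. The lifted directions form a covering space $\cE\to\cP^\circ$. Its topology is defined in foliation charts, by moving $x$ and a nearby point $y$ continuously.

The lifts $\tilde g$ act on $\cE$. We define two maps which commute with all of them.
\begin{itemize}
\item The map $\sigma\colon\cE\to\cE$ moves $y$ counterclockwise around $x$, in a foliation chart, until it reaches the opposite stable direction. We have $\sigma^2=T$, and the powers of $\sigma$ act freely and transitively on each fiber.
\item The map $e\colon\cE\to\RR$ follows the ray from $x$ in the given direction, turning into the leftmost prong if it meets a singular point. It records the endpoint of this ray, lifted to $\RR$ by the determination of the argument.
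\end{itemize}
The map $e$ need not be continuous, but the following property is enough.

\begin{lemm}\label{l.bounded}
For every tile $B$, the map $e$ is bounded on each continuous section of $\cE$ over $B^\circ$.
\end{lemm}
\begin{proof}
Say that the directions of the section point to the right in $B$. Choose a nonsingular unstable leaf through the interior of $B$. It cuts $\cD$ into two closed half-discs. Let $\cD_+$ be the one on the right. Let $I$ be a vertical segment of $B$ lying strictly between this leaf and the left side of $B$.

Sliding $x$ along a horizontal segment of $B^\circ$ does not change the lifted endpoint. It therefore suffices to consider $x\in I$. The ray from $x$ enters $\cD_+$ at a point $y(x)$, which depends continuously on $x$, and it stays in $\cD_+$. The section gives a continuous determination of the argument on the arc $\{(x,y(x)):x\in I\}$. This extends to the compact simply connected set $I\times\cD_+\subset C$. Hence all the lifted endpoints lie in one lift of the arc $\cD_+\cap\partial\cP$.
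\end{proof}

\subsection{The lifts of the circle action}
Call $u\in H^1(V;\ZZ)$ \emph{normalized} if $u(m_i)=p_i-2$ for all $i$ and $u$ satisfies the parity condition (2) of Definition~\ref{d.balanced}. Thus $(\psi,c)$ is balanced exactly when $c$ is a Birkhoff class and one of $\pm c$ is normalized.

\begin{prop}\label{p.lifts}
There is a bijection $u\mapsto\rho_u$ from the normalized classes to the lifts of the action of $G$ on $\partial\cP$. There are also functions $E_n\colon\hat\cP\to\RR$, for $n\in\ZZ$, such that:
\begin{enumerate}
\item $E_{n+2}=E_n+1$;
\item each $E_n$ is bounded on each lifted tile;
\item if $h\in\pi$ projects to $g\in G$, then
$$\rho_u(g)\big(E_n(\hat x)\big)=E_{n+u(h)}(h\hat x).$$
\end{enumerate}
\end{prop}
\begin{proof}
Since $\hat\cP$ is simply connected, its projection to $\cP^\circ$ lifts to a continuous map $s\colon\hat\cP\to\cE$. Set $E_n=e\circ\sigma^n\circ s$. Then (1) follows from $\sigma^2=T$, and (2) from Lemma~\ref{l.bounded}.

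Let $h\in\pi$ project to $g$, and let $\tilde g$ be a lift of $g|_{\partial\cP}$. The points $\tilde g\,s(\hat x)$ and $s(h\hat x)$ lie in the same fiber of $\cE$. So there is an integer $n$ with
\begin{equation}\label{e.direction}
\tilde g\,s(\hat x)=\sigma^{n}s(h\hat x).
\end{equation}
By continuity, $n$ does not depend on $\hat x$. It is additive under composition of the pairs $(h,\tilde g)$, and replacing $\tilde g$ by $T\tilde g$ adds $2$ to it. It is odd exactly when $h$ reverses the orientation of the stable leaves of $\hat\cP$. Since $h$ preserves the orientation of $\hat\cP$, this means that it reverses their transverse orientation.

Consequently, setting $n=u(h)$ in (\ref{e.direction}) gives a bijection between the classes $u$ satisfying the parity condition and the lifts of the action of $\pi$ on $\partial\cP$. Applying $e\circ\sigma^{n'}$ to (\ref{e.direction}), for any $n'\in\ZZ$, gives (3).

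It remains to see which of these lifts factor through $G$. A $p$-prong singularity has index $(2-p)/2$. So a stable direction makes $2-p$ half-turns when its base point goes once counterclockwise around the singularity. In other words,
$$s(m_i\hat x)=\sigma^{2-p_i}s(\hat x).$$
By (\ref{e.direction}), the meridian $m_i$ acts on $\RR$ as the translation by $(u(m_i)+2-p_i)/2$. All the meridians act trivially if and only if $u$ is normalized.
\end{proof}

\begin{rema}\label{r.reversal}
A quarter turn identifies the lifted stable directions with the lifted unstable ones, equivariantly. Hence both foliations give the same bijection. Reversing time exchanges the foliations and reverses the orientation of $\cP$. It therefore replaces $u$ by $-u$ and conjugates $\rho_u$ by a reflection of $\RR$.
\end{rema}

\section{From a balanced pair to an Anosov flow}\label{s.existence}

Fix a balanced pair $(\psi,c)$, and set $u=\varepsilon c$ and $\rho=\rho_u$. This makes sense by Lemma~\ref{l.rectangle}. The group $G$ acts through $\rho$ on
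$$\cT=\{(x,y,z)\in\RR^3: x<y<z<x+1\}\simeq\RR^3.$$
The main step of the construction is the following.

\begin{prop}\label{p.proper}
The action of $G$ on $\cT$ is properly discontinuous.
\end{prop}

The proof rests on an alternative. Elements of $G$ which keep a point of $\cP$ in a compact set have to translate $\RR$ by a large amount. Elements which move every compact set far away collapse the circle at infinity.

\subsection{Elements which keep a point in a compact set}

\begin{lemm}\label{l.finite}
Let $K\subset\cP$ be compact and let $R>0$. Only finitely many $g\in G$ satisfy both $gK\cap K\neq\emptyset$ and $|\rho(g)(0)|\leq R$.
\end{lemm}
\begin{proof}
Cover a neighbourhood of $K$ by finitely many tiles. Choose one lifted tile over each, and let $\hat K$ be their union.

Let $g$ be as in the statement. The neighbourhood and its image under $g$ share an open set, hence a nonsingular point. So there are $h\in\pi$ projecting to $g$ and $\hat x\in\hat K$ with $h\hat x\in\hat K$. Proposition~\ref{p.lifts} gives
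$$\rho(g)\big(E_0(\hat x)\big)=E_{u(h)}(h\hat x).$$
The left side is bounded independently of $g$, because $E_0$ is bounded on $\hat K$ and $\rho(g)$ moves every point by at most $R+1$. The right side differs from $u(h)/2$ by a bounded amount. Hence $|c(h)|=|u(h)|\leq R'$, for some $R'$ depending only on $\hat K$ and $R$.

By (\ref{e.deck}), the deck transformation $h$ sends a point of $\hat K\times\{0\}$ into $\hat K\times[-R',R']$. These sets are relatively compact in the universal cover of $\overline V$, by Lemma~\ref{l.rectangle}. This leaves finitely many possibilities for $h$, and hence for $g$.
\end{proof}

\subsection{Elements which leave every compact set}

\begin{lemm}\label{l.limit}
Let $F$ be one of the two foliations, and let $J_n$ be segments or rays in leaves of $F$. Suppose that their closures converge, in the Hausdorff topology, to $J\subset\cD$. Then $J$ is a single point, or it is contained in the closure of one leaf of $F$.
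\end{lemm}
\begin{proof}
The set $J$ is compact and connected. By Theorem~\ref{t.circle}(3), the set $J\cap\cP$ is contained in one leaf $L$ of $F$.

Suppose that $J$ contains an open arc of $\partial\cP$. Some leaf $L'$ of $F$ has an endpoint in this arc, and its closure separates two points of $J$ in $\cD$. So the closures of $J_n$ and $L'$ meet for large $n$. Distinct leaves of $F$ have disjoint closures, so $J_n\subset L'$. Then $J\cap\partial\cP$ is finite, a contradiction.

Thus $J\cap\partial\cP$ is totally disconnected, and so is the open subset $J\setminus\overline L$ of $J$. In a continuum with more than one point, every non-empty open set contains a nontrivial connected set. The lemma follows.
\end{proof}

\begin{lemm}\label{l.collapse}
Let $g_n\in G$. Assume that for every compact $K\subset\cP$, one has $g_nK\cap K=\emptyset$ for large $n$. Then, after extraction, there is $\xi\in\partial\cP$ such that $g_n\eta\to\xi$ for all $\eta$ in a dense subset of $\partial\cP$.
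\end{lemm}
\begin{proof}
Fix $x_0\in\cP$ and extract a subsequence with $g_nx_0\to\xi\in\partial\cP$. For a compact segment $I$ of a leaf, every Hausdorff limit of $g_nI$ lies in $\partial\cP$. By Lemma~\ref{l.limit} it is a point, so the diameter of $g_nI$ tends to zero. Any $x\in\cP$ is joined to $x_0$ by finitely many such segments. Hence $g_nx\to\xi$ for every $x\in\cP$.

By Theorem~\ref{t.circle}(1), one of the two foliations, say $F$, has no ray ending at $\xi$. Let $r$ be a ray of $F$ with endpoint $\eta$. Every Hausdorff limit of $g_n\overline r$ contains $\xi$, so it is not contained in the closure of a leaf of $F$. By Lemma~\ref{l.limit} it equals $\{\xi\}$. Thus $g_n\eta\to\xi$, and these points $\eta$ are dense by Theorem~\ref{t.circle}(2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.proper}]
Suppose that there are distinct $g_n\in G$ and points $w_n\in\cT$ with $w_n\to w\in\cT$ and $\rho(g_n)w_n\to w'\in\cT$. Then $\rho(g_n)(0)$ is bounded. By Lemma~\ref{l.finite}, the sequence $g_n$ satisfies the hypothesis of Lemma~\ref{l.collapse}. Let $\xi$ be the resulting point.

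Each point of $\cT$ projects to three distinct points of $\partial\cP$, which cut the circle into three arcs. Choose $\eta_1,\eta_2,\eta_3$, one in each open arc of $w$, with $g_n\eta_j\to\xi$. For large $n$ they lie in the three arcs of $w_n$. Their images then lie in the three arcs of $\rho(g_n)w_n$. In the limit, $\xi$ belongs to all three closed arcs of $w'$, which is impossible.
\end{proof}

\subsection{The flow on the space of triples}
We now carry out Thurston's construction \cite{Th}.

\begin{prop}\label{p.flow}
There is an $\RR$-covered Anosov flow $X(\psi,c)$ on $M$, with transversely orientable foliations, whose action in Theorem~\ref{t.skew} is $\rho$.
\end{prop}
\begin{proof}
As $G$ is torsion free, it acts freely on $\cT$. The quotient $\cT/G$ is an irreducible aspherical $3$-manifold with fundamental group $G$. It is closed, because $H_3(G;\ZZ)\neq0$. Since $M$ is hyperbolic, there is a homeomorphism $\cT/G\to M$ inducing the identity of $G$, unique up to isotopy \cite{GMT}.

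The lines of $\cT$ on which $x$ and $z$ are constant, oriented by increasing $y$, project to the orbits of a nonsingular flow on $M$. Its orbit space is the strip $\{x<z<x+1\}$.

Lift a metric from $M$ to $\cT$. The condition $x<y'<z$ on a pair of points $(x,y,z)$, $(x',y',z')$ defines a $G$-invariant neighbourhood of the diagonal. By cocompactness, there is $\delta>0$ such that it holds whenever the two points are $\delta$-close.

Suppose that two lifted orbits remain $\delta$-close in the future, up to an increasing reparametrization. Along the second one $y'$ tends to $z'$, so $z'\leq z$. By symmetry $z=z'$. In the same way, two orbits which remain $\delta$-close in the past have $x=x'$. The flow is therefore expansive, hence pseudo-Anosov.

The same argument shows that, in the strip, each stable leaf lies in a level set of $z$ and each unstable leaf in a level set of $x$. So there is no singular orbit, and the leaves are exactly these level sets. Since $M$ is atoroidal, the flow is transitive, and it is equivalent to a smooth Anosov flow. Its leaf spaces are lines, on which $G$ acts by the orientation-preserving action $\rho$.
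\end{proof}

By Remark~\ref{r.reversal}, the pairs $(\psi,c)$ and $(-\psi,-c)$ give equivalent flows.

\section{From an Anosov flow to a balanced pair}\label{s.converse}

We now show that $(\psi,c)\mapsto X(\psi,c)$ is a bijection. In this section $M$ is hyperbolic.

\subsection{The regulating flow is balanced}

\begin{prop}\label{p.onto}
Every $\RR$-covered Anosov flow $X$ on $M$ with transversely orientable foliations is equivalent to $X(\psi,c)$ for some balanced pair $(\psi,c)$.
\end{prop}
\begin{proof}
Let $\psi$ be given by Theorem~\ref{t.regulating}. Transporting everything by an equivalence, we may assume that $\psi$ has a blow-up $\overline V$. After a change of coordinate on $\RR$, the action $\rho_X$ is a lift of the action on $\partial\cP$. By Proposition~\ref{p.lifts}, it equals $\rho_u$ for a normalized class $u$. In view of Theorem~\ref{t.skew}, we only need to prove that one of $\pm u$ is a Birkhoff class.

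Let $W$ be the universal cover of $\overline V$. Choose a smooth function $t\colon W\to\RR$ with $t(hw)=t(w)+u(h)$ for $h\in\pi$. We regard $\ell$ as a function on $W$ through the map $W\to\tilde M$. For an interior point $w$, let $\hat x(w)\in\hat\cP$ be its orbit. We claim that
\begin{equation}\label{e.height}
\ell(w)-E_0(\hat x(w))-\tfrac12\,t(w)\quad\mbox{is bounded on the interior of }W.
\end{equation}

Let $\Delta\subset W$ be a compact set whose translates cover $W$. The interior points in a small neighbourhood of a point of $\partial W$ project into at most two adjacent lifted tiles, at the corresponding singular point. So $\hat x(\Delta\setminus\partial W)$ is covered by finitely many lifted tiles. On this set, $E_n=n/2+O(1)$, uniformly in $n$.

Write $w=hw_0$ with $w_0\in\Delta$, and let $g$ be the image of $h$ in $G$. Proposition~\ref{p.lifts} gives
$$\ell(w)-E_0(\hat x(w))=\rho_u(g)\big(\ell(w_0)\big)-\rho_u(g)\big(E_{-u(h)}(\hat x(w_0))\big).$$
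An increasing homeomorphism commuting with $T$ changes the difference of two numbers by less than $1$. So the right side is $u(h)/2+O(1)$. Since $t(w)=u(h)+O(1)$, this proves (\ref{e.height}).

There is a sign $\varepsilon$ such that $\varepsilon\ell$ increases along every lifted orbit of $\psi$. The time needed for it to increase by $1$ is a finite, continuous and $G$-invariant function on $\tilde M$, so it is bounded. On the other hand, $E_0(\hat x(w))$ is constant along orbits. By (\ref{e.height}), there is therefore $\tau>0$ such that
$$\varepsilon\big(t(\psi^\tau w)-t(w)\big)\geq1$$
on the interior of $W$, and by continuity on all of $W$. The function
$$w\mapsto\frac{\varepsilon}{\tau}\int_0^\tau t(\psi^r w)\,dr$$
has derivative at least $1/\tau$ along the flow. It descends to a fibration $\overline V\to\RR/\ZZ$ in the class $c=\varepsilon u$. Hence $(\psi,c)$ is balanced.
\end{proof}

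\subsection{Uniqueness}

\begin{prop}\label{p.injective}
If $X(\psi,c)$ and $X(\psi',c')$ are equivalent, then the two balanced pairs agree up to isotopy, reparametrization and time reversal.
\end{prop}
\begin{proof}
Let $u$ and $u'$ be the normalized classes. The equivalence induces an equivariant homeomorphism between the two strips, preserving or exchanging their foliations. The foliated strip determines $T$ up to inversion. So $\rho_u$ and $\rho_{u'}$ are conjugate by a homeomorphism $H$ of $\RR$ with $HT=T^{\pm1}H$. In particular, the actions on the two circles at infinity are conjugate.

By Theorem~\ref{t.circle}(4), an element $g\neq1$ has a fixed point in the orbit space if and only if one of its nontrivial powers has more than two fixed points at infinity. Theorem~\ref{t.BFM} then shows that $\psi$ and $\psi'$ are equivalent. We may thus assume that $\psi'=\psi$. Now $H$ induces a homeomorphism $\overline H$ of $\partial\cP$ which commutes with $G$.

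We claim that $\overline H$ preserves the orientation. Let $x\in\cP^\circ$ be a lift of a periodic orbit. By Theorem~\ref{t.circle}(4), the map $\overline H$ preserves the pair of endpoints of $F^s(x)$ and the pair of endpoints of $F^u(x)$. These pairs are linked. If $\overline H$ reversed the orientation, it would fix one of them pointwise. There are infinitely many such $x$, on distinct leaves, whereas an orientation-reversing homeomorphism of the circle has only two fixed points. This proves the claim.

Therefore $\rho_u(g)$ and $\rho_{u'}(g)$ have the same translation number for every $g$. They lift the same homeomorphism of the circle, so they are equal. By Proposition~\ref{p.lifts} we get $u=u'$. Only one of $\pm u$ is a Birkhoff class, so $c=c'$.
\end{proof}

\subsection{Proof of the classification}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Hyperbolicity was proved after Lemma~\ref{l.rectangle}. The map of Proposition~\ref{p.flow} is bijective by Propositions~\ref{p.onto} and~\ref{p.injective}.
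\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.list}]
By Section~\ref{ss.blowup}, a pseudo-Anosov flow with a Birkhoff class $c$ amounts to a pseudo-Anosov homeomorphism $f$ of $(S,\Sigma)$, transitive on components and with singularities in $\Sigma$, together with surgery slopes giving at least three prongs each. Time reversal replaces $f$ by $f^{-1}$. Condition (1) of Definition~\ref{d.balanced} says that the surgeries are balanced.

Condition (2) says that the double cover of $V$ on which the stable foliation is transversely oriented is the one defined by $c$ modulo $2$. This cover is the mapping torus of $f^2$. Equivalently, the foliations of $S$ have orientations which $f$ reverses. Equipped with their transverse measures, they make $S$ a translation surface on which $f$ has derivative $\mathrm{diag}(-\lambda^{-1},-\lambda)$. The statement now follows from Theorem~\ref{t.main}.
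\end{proof}

\section{Surgeries on fibered knots}\label{s.knots}

\begin{proof}[Proof of Theorem~\ref{t.knots}]
Let $N$ be the exterior of $K$, with the blown-up suspension flow of the monodromy. If $Y$ is an integer homology sphere, then $H^2(N;\ZZ)=0$, so the plane field tangent to the fibers is trivial. Let $V$ be the complement in $N$ of the interior singular orbits, and let $t\in H^1(V;\ZZ)$ be the class of the fibration.

Fix a trivialization of the plane field. For a loop $\alpha$ in $V$, let $-u_0(\alpha)$ be the number of half-turns made along $\alpha$ by the stable line field. Then $u_0$ satisfies the parity condition. By the index formula, $u_0(m_i)=p_i-2$ for each interior singular orbit. Since $t(m_i)=0$, the same is true of
$$u_n=u_0+2nt,\qquad n\in\ZZ.$$
The cone of classes dual to cross-sections is open and contains $t$. So one of $\pm u_n$ is dual to a cross-section when $|n|$ is large. It remains to satisfy the condition on the new meridian.

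Let $l$ be the oriented boundary of a fiber of $N$, and let $\mu$ be the meridian of $K$, with $t(\mu)=1$. Let $d\geq1$ be the number of stable prongs of the monodromy at the boundary. Let $\iota\colon H_1(\partial N)\to\ZZ$ count the algebraic intersections with the stable half-leaves. We fix its sign by $\iota(-l)=d$, since $-l$ turns counterclockwise around the puncture.

A loop on $\partial N$ reverses the transverse orientation of the stable foliation exactly when it crosses an odd number of prongs. Hence $v=(u_0-\iota)/2$ takes integer values on $H_1(\partial N)$. The number $u_0(l)$ is the sum of $p-2$ over the interior singular points of a fiber. By the Euler--Poincar\'e formula, it equals $4g-4-(d-2)$. Therefore
$$v(l)=2g-1.$$

Let $m=-(a\mu+bl)$, with $b>0$ and $a\neq0$. If $|a/b|$ is small, then $\iota(m)=bd-a\,\iota(\mu)\geq3$. Fried surgery then gives a pseudo-Anosov flow on $Y_{a/b}(K)$. Its new orbit has $\iota(m)$ prongs and oriented meridian $m$. The condition $u_n(m)=\iota(m)-2$ reads
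$$a\big(n+v(\mu)\big)+(2g-1)b=1.$$
This has an integer solution $n$ when $(2g-1)b\equiv1\pmod a$. Moreover $|n|\geq(b-1)/|a|-|v(\mu)|$, which is large when $|a/b|$ is small. We obtain a balanced pair, and Theorem~\ref{t.main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.homology}]
By the theorem of Lutz and Martinet, $Y$ has a contact structure which is trivial as a plane bundle. By Giroux's theorem and \cite{CoHo}, it is supported by an open book with connected binding $K$ and pseudo-Anosov monodromy. On the exterior of $K$, the contact planes are homotopic to the planes tangent to the pages. So Theorem~\ref{t.knots} applies to $K$. Finally, a $1/b$-surgery on a null-homologous knot does not change integral homology.
\end{proof}

\section{Explicit examples}\label{s.explicit}

\subsection{Two knots in $S^3$}
The monodromy of the figure-eight knot is a linear map of the torus with positive eigenvalues. Its stable foliation is transversely orientable on the knot exterior, and its two stable half-leaves end on meridians. After $a/b$-surgery with $b>0$, the new orbit has $2b$ prongs. The Birkhoff classes with the right parity are $c=2nt$, for $n\geq1$. The pair is balanced when
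$$2n|a|=2b-2>0.$$
This gives all the slopes with $b\geq2$ and $b\equiv1\pmod a$.

The monodromy of the $(-2,3,7)$-pretzel knot has no interior singularity, and it reverses an orientation of its foliations (see \cite{Zu}). Its stable half-leaves end on a single curve of slope $18$. The Birkhoff classes with the right parity are $c=nt$, for $n\geq1$ odd, and the condition is
$$n|a|=|a-18b|-2>0.$$
Taking $n=1$, we find $\RR$-covered Anosov flows for all the slopes
$$9-\frac1b,\qquad b\geq1.$$
These slopes converge to $9$ from below. All surgeries of slope at least $9$ on this knot are L-spaces, so they carry no transversely orientable taut foliation.

\subsection{A second proof for the figure-eight knot}\label{ss.check}
The following argument is independent of the rest of the paper.

\begin{prop}
For $b\geq2$, the $\pm(b-1)/b$-surgeries on the figure-eight knot carry Anosov flows.
\end{prop}
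\begin{proof}
Let $O$ be a hyperbolic torus with one cone point of order $b$. Its unit tangent bundle $T^1O$ is a closed manifold, on which the geodesic flow is Anosov. Let $O^\circ$ be the complement of the cone point. A parallel vector field for the flat conformal metric of the torus identifies $T^1O^\circ$ with $O^\circ\times S^1$.

Near the cone point, the flat coordinate is $w=\zeta^b$, where $\zeta$ is a uniformizing coordinate. The vector field $\partial_\zeta=b\,\zeta^{b-1}\partial_w$ defines a meridian disc of the singular fiber. Its boundary turns $b$ times around the puncture and $b-1$ times around $S^1$. So $T^1O$ is the filling of $O^\circ\times S^1$ along this curve.

Let $\alpha$ and $\beta$ be simple closed geodesics in $O^\circ$ which meet once. They are essential simple curves of the torus, so they have winding number zero. Their tangent lifts are therefore graphs of null-homotopic maps to $S^1$. Deform each map to a constant, keeping its value at $\alpha\cap\beta$. This isotopes the two periodic orbits, disjointly, to curves $\alpha\times\{\theta_1\}$ and $\beta\times\{\theta_2\}$, with $\theta_1\neq\theta_2$.

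The $S^1$-direction is transverse both to the weak stable foliation and to the surfaces $O^\circ\times\{\theta\}$. Hence the isotopy takes the stable framing of each orbit to the framing given by the surface containing it. Goodman surgeries with coefficients $+1$ and $-1$ on the two orbits thus insert Dehn twists of opposite signs along $\alpha$ and $\beta$ in the monodromy. They turn $O^\circ\times S^1$ into the complement of the figure-eight knot, with $S^1$ as meridian and the loop around the puncture as longitude.

The resulting Anosov flow lives on the filling of slope $(b-1)/b$, up to sign. Both signs occur, since the knot is amphichiral.
\end{proof}

\end{document}
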